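# The Dreizin–Dykhne law for the strong-field magnetoresistance of three-dimensional random composites

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dreizin and Dykhne predicted in 1972 that the transverse conductivity of a three-dimensional random conductor decays like $B^{-4/3}$ in a strong magnetic field $B$, so that its resistivity grows like $B^{2/3}$. We prove this law with matching upper and lower bounds. The result covers every statistically isotropic mixture of two isotropic conductors with different nonzero Hall coefficients, provided it has finite range of dependence and finite specific surface. There is no restriction on volume fractions or on the finite contrast. For smooth media we also prove that the prefactor converges and is universal.

## 1. Introduction and results

### 1.1 The problem and earlier work

Write $y=(x,z)\in\mathbb R^2\times\mathbb R$. The symbols $\nabla$ and $\operatorname{div}$ refer to the horizontal variable $x$. Let $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$, extended by zeros when a $3\times3$ matrix is needed.

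An isotropic conductor with resistivity $r(y)$ and Hall coefficient $R(y)$, placed in a vertical field $B$, has resistivity tensor
$$\rho=\sigma^{-1}=rI-BRJ.\tag{1}$$
Its dissipative part does not depend on $B$. The basic question of strong-field magnetotransport is how the effective tensors $\sigma_*$ and $\rho_*=\sigma_*^{-1}$ behave as $B\to\infty$.

Herring [H] found by perturbation theory that fluctuations of $R$ have a large effect. Dreizin and Dykhne [DD] predicted that the transverse conductivity $a_*=(\sigma_*)_{11}$ has order $B^{-4/3}$. The heuristic is as follows. A particle diffuses vertically and drifts horizontally with a random velocity of size $1/B$. In time $T$ it visits $\sqrt T$ independent layers and moves sideways by $T^{3/4}/B$. It therefore reaches a new environment when $T\approx B^{4/3}$. Later physical treatments include [Kv, IK] and the effective-medium analysis [BS].

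The rigorous results known to me do not determine the exponent.

* The elementary bounds of Briane and Milton [BM] give $B^{-2}\lesssim a_*\lesssim1$ for (1). Their Hashin–Shtrikman bounds for geometrically isotropic composites allow the same range of exponents.
* For regular media, the standard second-order upper bound (see [AM]) gives $a_*\lesssim B^{-1}$.
* The recent bounds of Kern and Milton [KM] concern weak fields.
* Exact strong-field laws obtained by duality, such as [GS], are two-dimensional.

I know of no earlier proof of either half of the Dreizin–Dykhne law.

### 1.2 Setting

We use the usual setting of stochastic homogenization [JKO]. The group $\mathbb R^3$ acts measurably and ergodically on a probability space $\Omega$, preserving the measure. Random variables are identified with stationary fields, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. Let $L^2_{\rm pot}$ be the closure of the space of three-dimensional gradients of stationary fields.

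For $\bar e\in\mathbb R^3$ there is a unique $e\in\bar e+L^2_{\rm pot}$ with $\sigma e\perp L^2_{\rm pot}$. The effective tensor is defined by $\sigma_*\bar e=\mathbb E[\sigma e]$. It satisfies $\bar e\cdot\sigma_*\bar e=\mathbb E[e\cdot\sigma e]$ and $(\sigma^T)_*=\sigma_*^T$. Adding a constant antisymmetric matrix to $\sigma$ adds the same matrix to $\sigma_*$.

### 1.3 Results

**Theorem 1 (the law for isotropic composites).** In (1), let $r$ and $|R|$ be bounded above and below by positive constants. Put $\bar n=\mathbb E[1/R]$ and $h=1/R-\bar n$. Suppose that $h\not\equiv0$ has finite range of dependence, has rotation-invariant covariance, and satisfies
$$\mathbb E|h(y)-h(0)|^2\le C|y|.$$
Then, uniformly in $B\ge1$ and in horizontal unit vectors $v$,
$$v\cdot\sigma_*v\asymp B^{-4/3},\qquad v\cdot\rho_*v\asymp\begin{cases}B^{2/3},&\bar n\ne0,\\ B^{4/3},&\bar n=0,\end{cases}\qquad(\rho_*)_{33}\asymp1 .$$
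If $\bar n\neq0$, the horizontal block of $\rho_*$ is $-BJ/\bar n+O(B^{2/3})$.

For a two-phase composite, the increment condition holds whenever the mean interface area per unit volume is finite. An example is the Poisson model of overlapping balls of fixed radius, at any density.

Theorem 1 follows from a two-parameter result that needs no isotropy. Consider
$$\sigma=\begin{pmatrix}\varepsilon^2A+(c_0+\eta h)J&0\\0&b\end{pmatrix},\qquad0<\eta\le\varepsilon\le1,\quad c_0\in\mathbb R.\tag{2}$$
The stationary fields $A$ and $b$ may depend on the parameters. They satisfy $v\cdot Av\ge\Lambda^{-1}|v|^2$, $|A|\le\Lambda$ and $\Lambda^{-1}\le b\le\Lambda$. The stationary field $h$ is fixed, bounded and centered. We impose three hypotheses on it.

* **(F)** The restrictions of $h$ to two sets at distance at least $1$ are independent.
* **(N)** $Q(0)>0$, where $Q(x)=\int_{\mathbb R}\mathbb E[h(x,z)h(0,0)]\,dz$.
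* **(R)** For some $s\in(3/4,1)$, all $x$, and all compactly supported $\psi\in L^2(\mathbb R)$,
$$\Big\|\int\psi(z)\big(h(x,z)-h(0,z)\big)\,dz\Big\|\le C|x|^s\|\psi\|_{L^2}.$$

Under (F), every $h$ that is uniformly Lipschitz in $x$ satisfies (R). Indeed, $z\mapsto h(x,z)-h(0,z)$ is centered, has range $1$, and is bounded by $C\min(1,|x|)$.

**Theorem 2 (sharp bounds).** Assume (F), (N) and (R). Put
$$\lambda=\max(\varepsilon^2,\eta^{4/3}),\qquad D=\operatorname{diag}(\sqrt\lambda,\sqrt\lambda,1),$$
and define $\Sigma$ by $\sigma_*=c_0J+D\Sigma D$. Then
$$v\cdot\Sigma v\ge C^{-1}|v|^2\quad(v\in\mathbb R^3),\qquad|\Sigma|\le C,\tag{3}$$
where $C$ depends only on $\Lambda$ and the law of $h$.

**Theorem 3 (exact asymptotics and universality).** Assume (F) and (N), and that every horizontal derivative of $h$ is bounded. Let $b$ be fixed, with finite range of dependence, and put $\bar b=1/\mathbb E[1/b]$. There is a symmetric positive definite $2\times2$ matrix $\mathsf K(Q)$, depending only on $Q$, such that
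$$\Sigma\longrightarrow\begin{pmatrix}\bar b^{-1/3}\,\mathsf K(Q)&0\\0&\bar b\end{pmatrix}\qquad\text{as }\varepsilon^2/\eta^{4/3}\to0 .$$
It satisfies $\mathsf K(\alpha^2Q)=\alpha^{4/3}\mathsf K(Q)$ for $\alpha>0$. If $Q$ is radial, then $\mathsf K(Q)=\mathsf k(Q)I$ for a scalar $\mathsf k(Q)>0$.

For such a medium of the form (1), with $Q$ radial and $\bar n\neq0$, this gives
$$(\rho_*)_{11}=\big(\mathsf k(Q)+o(1)\big)\,\frac{\mathbb E[r]^{1/3}}{\mathbb E[1/R]^2}\,B^{2/3},\qquad(\rho_*)_{33}\to\mathbb E[r].\tag{4}$$

Hypothesis (N) cannot be dropped.

**Proposition 4 (saturation).** If $h$ is uniformly Lipschitz, satisfies (F), and has $Q(0)=0$, then (3) holds with $\lambda=\varepsilon^2$.

Thus Lipschitz media (1) of finite range with $\bar n\ne0$ obey a dichotomy. Their transverse resistivity stays bounded if $Q(0)=0$, and otherwise grows like $B^{2/3}$. For sharp interfaces we obtain the exact order, but we do not prove that the prefactor converges.

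**Method.** After rescaling, horizontal ellipticity degenerates and the Hall term approaches a white noise in the vertical direction. We show that this noise turns vertical regularity into horizontal regularity. The idea is related to velocity averaging and kinetic Poincaré inequalities [Bo, AAMN].

The new ingredient is to estimate the conditional expectation of the electric field with respect to a specially built filtration. Independence then replaces pointwise bounds on the drift, which are unavailable at interfaces. The uniqueness argument in Section 5 uses commutators as in [DL] and sublinearity of correctors as in [Oe, Fe].

## 2. Rescaling and reduction to one estimate

We may take $c_0=0$. Set
$$\kappa=\eta^{2/3},\qquad\nu=\varepsilon^2/\kappa^2\ge\kappa,\qquad t=\kappa z,\qquad\xi(x,t)=\kappa^{-1/2}h(x,t/\kappa).$$
Fields are now written in the variables $(x,t)$, and $f(t)$ denotes the random variable $f(0,t)$. Any random variable generates a field on $\mathbb R^2$ by horizontal shifts. In this way $\nabla$, horizontal convolutions, and multipliers in the horizontal frequency $p$ act on $L^2(\Omega)$.

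Fix $v\in\mathbb R^3$, and write the electric field with mean $D^{-1}v$ as $e=(g,\kappa\dot u)$. Then $g=\nabla u$ and $\dot u=\partial_tu$ for a nonstationary potential $u$, and
$$\partial_t(b\dot u)+\operatorname{div}(\nu Ag+\xi Jg)=0,\qquad\partial_tg=\nabla\dot u.\tag{5}$$
Put $E^2=\nu\|g\|^2+\|\dot u\|^2$. Then $\kappa^2E^2\le\Lambda\,v\cdot\Sigma v$.

Let $w$ and $\nabla w$ belong to $L^2(\Omega)$, and let $\phi\in C_c^1(\mathbb R)$. Test (5) with the random variable $\int\phi(t)w(-t)\,dt$ and use stationarity. This gives
$$\Big|\int\phi(t)\,\mathbb E\big[g(t)\cdot\xi(t)J^T\nabla w\big]dt\Big|\le\Lambda E\big(\|\phi'\|_{L^1}\|w\|+\sqrt\nu\,\|\phi\|_{L^1}\|\nabla w\|\big).\tag{6}$$

**Proposition 5.** Under (F), (N) and (R),
$$|\mathbb Eg|+|\mathbb E[\xi g]|\le CE,$$
with $C$ independent of $\kappa$ and $\nu$.

**Proof of Theorem 2 from Proposition 5.** Let $\hat\nu=\max(1,\sqrt\nu)$, so that $\sqrt\lambda=\kappa\hat\nu$. Then
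$$v=\kappa\big(\hat\nu\,\mathbb Eg,\ \mathbb E\dot u\big),\qquad\Sigma v=\kappa\big(\hat\nu^{-1}\mathbb E[\nu Ag+\xi Jg],\ \mathbb E[b\dot u]\big).\tag{7}$$
By Proposition 5 and the definition of $E$, both vectors have length at most $C\kappa E$. Hence $|v|^2+|\Sigma v|^2\le C\,v\cdot\Sigma v$, which implies (3). ∎

## 3. Proof of Proposition 5

### 3.1 The noise

For $S\subset\mathbb R$, let $\mathcal F(S)$ be the completed $\sigma$-algebra generated by $\xi$ on $\mathbb R^2\times S$. Sets at distance at least $\kappa$ give independent $\sigma$-algebras. Each $\mathcal F(S)$ is invariant under horizontal shifts, so conditioning on it commutes with horizontal multipliers.

Write $\xi[\psi]=\int\psi(t)\xi(t)\,dt$. For $q<\infty$ and $k>0$,
$$\|\xi[\psi]\|_{L^q(\Omega)}\le C_q\|\psi\|_{L^2},\qquad\|\mathbf 1_{|p|\ge k}\,\xi[\psi]\|\le Ck^{-s}\|\psi\|_{L^2}.\tag{8}$$

To see this, note that the rescaling $\psi\mapsto\kappa^{1/2}\psi(\kappa\,\cdot)$ preserves the $L^2$ norm, so we may take $\kappa=1$. For the first bound, split the integral into unit intervals and apply Hoeffding's inequality to the even and odd terms separately. For the second, average the square of (R) over $|x|\le1/k$. The average of $|e^{ip\cdot x}-1|^2$ is bounded below when $|p|\ge k$.

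Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi^2=1$. For $I=[t_I,t_I+\tau]$ put
$$\phi_I(t)=\tau^{-1/2}\phi\big((t-t_I)/\tau\big),\qquad\xi_I=\xi[\phi_I].$$

**Lemma 6.** There are constants $N_0\ge1$, $\delta_0>0$ and $C$ with the following property. Suppose $|I|\ge N_0\kappa$, and let $I^\circ\subset I$ be a finite union of intervals with $|I\setminus I^\circ|\le\delta_0|I|$. Then there is an $\mathcal F(I^\circ)$-measurable $V=(V_1,V_2)$ such that
$$|V|+|\nabla V|+|\nabla^2V|\le C\ \text{ a.s.},\qquad\mathbb E[\xi_IJ^T\nabla V_a]=\mathbf e_a\quad(a=1,2),$$
where $\mathbf e_1,\mathbf e_2$ is the standard basis of $\mathbb R^2$.

*Proof.* Let $\gamma$ be the standard Gaussian kernel on $\mathbb R^2$, and put $X=\nabla\gamma*\xi_I$. As $|I|/\kappa\to\infty$, the covariance of $\xi_I$ converges uniformly to $Q$. By (F) and (N), the function $\widehat Q\ge0$ is continuous and not identically zero. Hence
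$$\mathbb E[X\otimes X]\to(2\pi)^{-2}\int p\otimes p\;|\hat\gamma|^2\,\widehat Q\,dp>0.\tag{9}$$
Choose $N_0$ so that $\mathbb E[X\otimes X]$ is uniformly positive definite for $|I|\ge N_0\kappa$.

Let $\Theta(X)=X/\sqrt{1+|X|^2}$. For a unit vector $v$, Cauchy–Schwarz gives
$$\mathbb E[(v\cdot X)^2]^2\le\mathbb E\big[(v\cdot X)(v\cdot\Theta(X))\big]\;\mathbb E\big[|X|^2\sqrt{1+|X|^2}\big].$$
The last factor is bounded by (8). Thus $\mathbb E[X\otimes\Theta(X)]$ is uniformly positive definite.

Put $X^\circ=\nabla\gamma*\xi[\phi_I\mathbf 1_{I^\circ}]$ and $\tilde V=\gamma*\Theta(X^\circ)$. The field $\tilde V$ and its derivatives are bounded. By stationarity,
$$\mathbb E[\xi_I\nabla\tilde V_a]=-\mathbb E[X\,\Theta_a(X^\circ)].$$
Now $\Theta$ is Lipschitz and $\|X-X^\circ\|\le C\sqrt{\delta_0}$. For small $\delta_0$, the matrix with these two columns therefore has a uniformly bounded inverse. A constant linear transformation of $\tilde V$ gives $V$. ∎

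### 3.2 A filtration with reserved windows

A test function built from Lemma 6 depends on the noise throughout $I$. We will use such test functions at all scales at once. Each scale must therefore leave some noise untouched for the finer scales.

Let $\beta=\frac52-2s\in(\frac12,1)$ and $L=2^{1/\beta}>2$. For $j\ge0$ define
$$k_j=L^j,\qquad\ell_j=k_j^{-1/2},\qquad T_j=2^{-j}T_0,\qquad\tau_j=\theta T_0/k_j .$$
Here $\theta\le1/10$ is fixed so that $8\theta/(1-2/L)\le\delta_0$. The number $T_0\le1/10$ will be chosen last. Until then, constants $C$ do not depend on $T_0$. We have
$$\ell_j/T_j=k_j^{2-2s}/T_0,\qquad\tau_j/T_j=\theta(2/L)^j.\tag{10}$$

Call level $j$ *active* if $\tau_j\ge N_0\kappa$. The *windows* of an active level $j$ are the intervals
$$I=\big[(n+\tfrac12)T_j,\ (n+\tfrac12)T_j+\tau_j\big],\qquad n\in\mathbb Z.$$
For such a window, obtain $I^\circ$ by removing from $I$ the concentric triple $3I'$ of every window $I'$ of every active level $i>j$.

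For $i>j$, the left endpoint of $I$ is a multiple of $T_i$. A tripled level-$i$ window that meets $I$ starts to the right of this endpoint, and the $m$-th one starts at distance at least $0.4\,mT_i$ from it. So at most $2.5\,\tau_j/T_i$ of them meet $I$. By (10),
$$|I\setminus I^\circ|\le8\tau_j\sum_{i>j}\tau_i/T_i\le\delta_0|I|.$$
Let $V^I$ be the field that Lemma 6 provides.

Define an increasing family of $\sigma$-algebras by
$$\mathcal G_t=\mathcal F(S_t),\qquad S_t=(-\infty,t]\ \cup\bigcup_{I:\ \min I\le t}I^\circ,$$
where $I$ runs over the windows of all active levels. This family has two properties.

**(a)** If $t\in I$, then $V^I$ is $\mathcal G_t$-measurable.

**(b)** If $I_1,\dots,I_M$ are distinct level-$j$ windows in $[t_0+T_j,\infty)$, then $\mathcal G_{t_0},\mathcal F(I_1),\dots,\mathcal F(I_M)$ are mutually independent.

Property (a) is immediate. For (b), a window of level at least $j$ that starts by time $t_0$ ends by time $t_0+\tau_j$. For a window $I$ of level below $j$, the set $I^\circ$ misses every $3I_m$. Hence $S_{t_0},I_1,\dots,I_M$ are at mutual distance at least $\tau_j\ge\kappa$.

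Let $P_0=\mathbf 1_{|p|<1}$, and let $P_j=\mathbf 1_{k_{j-1}\le|p|<k_j}$ for $j\geq1$. Let $\Pi_j=P_j\,p\otimes p/|p|^2$, where the matrix is read as the identity at $p=0$. The projection $\Pi_j$ annihilates fields of the form $J^T\nabla f$, and $\Pi_jg=P_jg$. By (5),
$$\|\partial_tP_jg(t)\|\le k_jE.\tag{11}$$

Set
$$m_j=\sup_t\big\|\mathbb E[P_jg(t)\mid\mathcal G_t]\big\|,\qquad\mathcal M=E+\sup_jk_j^{-1/2}m_j .$$
Since $m_j\le\|g\|$, the quantity $\mathcal M$ is finite. Our goal is
$$\mathcal M\le CE.\tag{12}$$
This is a gain of half a horizontal derivative on the conditioned potential, uniformly as $\nu\to0$.

### 3.3 Two estimates

**Lemma 7.** Let $n:[t_0,t_0+S]\to L^2(\Omega)^2$ be continuous, with $n(t)$ measurable for $\mathcal G_t$. Suppose there are measures $\mu_i$, of total mass at most $\omega_i^2$, such that
$$\Big\|\Pi_i\int_Kn\,dt\Big\|^2\le\mu_i(K)$$
for every subinterval $K$. Then
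$$\Big|\int\mathbb E[g\cdot n]\,dt\Big|\le\mathcal M\sum_{i\ge0}k_i^{1/2}(1+S/\ell_i)^{1/2}\,\omega_i .$$

*Proof.* Fix $i$. Let $K=[t_1,t_2)$ have length at most $\ell_i$, and put $N(t)=\Pi_i\int_{t_1}^tn$. Integration by parts gives
$$\int_K\mathbb E[P_ig\cdot n]\,dt=\mathbb E[P_ig(t_2)\cdot N(t_2)]-\int_K\mathbb E[\partial_tP_ig\cdot N]\,dt .$$
The variable $N(t_2)$ is $\mathcal G_{t_2}$-measurable. By (11), the right side is therefore bounded in absolute value by
$$(m_i+\ell_ik_iE)\,\mu_i(K)^{1/2}\le k_i^{1/2}\mathcal M\,\mu_i(K)^{1/2}.$$
Partition the whole interval into at most $1+S/\ell_i$ such pieces and apply Cauchy–Schwarz. Then sum over $i$. ∎

**Lemma 8.** Let $I\subset[t_0+T_j,\infty)$ be a level-$j$ window. Let $F=P_jF\in L^2(\Omega)^2$ be $\mathcal G_{t_0}$-measurable with $\|F\|=1$, and put $w=V^I\cdot F$. Then, for $\psi$ supported in $I$ and all $i\ge0$,
$$\big\|\Pi_i\big(\xi[\psi]\,J^T\nabla w\big)\big\|\le Ck_j\max(k_i,k_j)^{-s}\|\psi\|_{L^2}.$$

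*Proof.* Normalize $\|\psi\|_{L^2}=1$, and write $Z=\xi[\psi]$ and $V=V^I$. By (b), the pair of fields $(Z,V)$ is independent of $F$. Also $\|\nabla F\|\le k_j$.

Split $Z=Z'+Z''$ with $Z'=\sum_{l\le j}P_lZ$. By (8), $\|\nabla Z'\|\le Ck_j^{1-s}$ and $\|Z''\|\le Ck_j^{-s}$. We have
$$Z\nabla w=\nabla(Z'w)-w\nabla Z'+Z''\nabla w .$$
By independence, all terms lie in $L^2$, and the last two have norm at most $Ck_j^{1-s}$. The first is annihilated by $\Pi_iJ^T$. This proves the claim for $i\le j+1$.

For $i\ge j+2$, write instead
$$Z\nabla w=\sum_a\big[(Z\nabla V_a)F_a+(ZV_a)\nabla F_a\big].$$
By (R) and the bounds on $V$, the fields $ZV_a$ and $Z\nabla V_a$ have horizontal increments of norm at most $C|x|^s$. They therefore satisfy the second bound in (8).

The spectral measure of a product of independent stationary fields is the convolution of their spectral measures. The frequencies of $F$ lie below $k_j<k_{i-1}/2$. So only frequencies above $k_{i-1}/2$ in the first factors contribute to $P_i$. This gives the bound $Ck_jk_i^{-s}$. ∎

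### 3.4 Proof of (12) and of Proposition 5

If $\nu\ge1$, then $m_j\le\|g\|\le E$, and (12) holds. Assume $\nu\le1$. For an inactive level $j$,
$$m_j\le\|g\|\le\kappa^{-1/2}E\le CT_0^{-1/2}k_j^{1/2}E.\tag{13}$$

Now let $j$ be active. Fix $t_0$, and take any $F$ as in Lemma 8. Let $\mathcal I$ be the set of level-$j$ windows contained in $[t_0+T_j,t_0+\ell_j]$. By (10), their number $M$ satisfies
$$M\ge\ell_j/T_j-3\ge k_j^{2-2s}/(2T_0).\tag{14}$$
For $I\in\mathcal I$ put
$$f_I(t)=\phi_I(t)\,\xi(t)\,J^T\nabla(V^I\cdot F),\qquad\bar f_I(t)=\mathbb E[f_I(t)\mid\mathcal G_{t_0}].$$

*The equation controls the pairing with $f_I$.* By (6),
$$\Big|\int\mathbb E[g\cdot f_I]\,dt\Big|\le CE\big(\tau_j^{-1/2}+\tau_j^{1/2}k_j\big)\le CT_0^{-1/2}k_j^{1/2}E.\tag{15}$$

*The conditional mean reproduces $F$.* By (b),
$$\bar f_I(t)=\sum_a\Big(\alpha_a(t)F_a+\phi_I(t)\,\mathbb E[\xi(t)V^I_a]\,J^T\nabla F_a\Big),$$
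where $\alpha_a(t)=\phi_I(t)\,\mathbb E[\xi(t)J^T\nabla V^I_a]$ is deterministic. The terms containing $J^T\nabla F_a$ are orthogonal to $g(t)$.

Lemma 6 gives $\int\alpha_a=\mathbf e_a$. Moreover $\int|\alpha_a|\le C$. To see this, apply (8) with $\psi$ equal to $\phi_I$ times the sign of a component of $\alpha_a$. Since $F=P_jF$, estimate (11) yields
$$\Big|\int\mathbb E[g\cdot\bar f_I]\,dt-\mathbb E[g(t_0)\cdot F]\Big|\le C\ell_jk_jE=Ck_j^{1/2}E.\tag{16}$$

*The fluctuation is small after averaging.* Put
$$n=\frac1M\sum_{I\in\mathcal I}(f_I-\bar f_I).$$
By (a), $n(t)$ is $\mathcal G_t$-measurable. For an interval $K$, property (b) shows that the variables $\Pi_i\int_K(f_I-\bar f_I)\,dt$ are independent and centered conditionally on $\mathcal G_{t_0}$. In particular they are orthogonal. Subtracting a conditional mean does not increase the norm, so Lemma 8 gives
$$\Big\|\Pi_i\int_Kn\,dt\Big\|^2\le\frac{Ck_j^2}{M^2\max(k_i,k_j)^{2s}}\sum_{I\in\mathcal I}\int_K\phi_I^2\,dt .$$
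Apply Lemma 7 with $S=\ell_j$ and $\omega_i=CM^{-1/2}k_j\max(k_i,k_j)^{-s}$. Using $s>3/4$ and then (14), we get
$$\begin{aligned}\Big|\int\mathbb E[g\cdot n]\,dt\Big|&\le\frac{C\mathcal M}{\sqrt M}\Big(k_j^{1-s}\sum_{i\le j}k_i^{1/2}+k_j^{3/4}\sum_{i>j}k_i^{3/4-s}\Big)\\&\le\frac{C\mathcal M}{\sqrt M}\,k_j^{3/2-s}\le CT_0^{1/2}k_j^{1/2}\mathcal M.\end{aligned}\tag{17}$$

Average (15) and (16) over $\mathcal I$, combine them with (17), and take the supremum over $F$ and $t_0$. Together with (13), this gives
$$\mathcal M\le CT_0^{-1/2}E+CT_0^{1/2}\mathcal M .$$
Choose $T_0$ so that $CT_0^{1/2}\le1/2$. This proves (12).

It follows that $|\mathbb Eg|\le m_0\le CE$. Finally, apply Lemma 7 on $[0,1]$ with $n(t)=\xi(t)\mathbf e_a$. By (8) we may take $d\mu_i=Ck_i^{-2s}dt$. Stationarity then gives
$$|\mathbb E[\xi g]|\le C\mathcal M\sum_ik_i^{3/4-s}\le CE .$$
This proves Proposition 5, and hence Theorem 2. ∎

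## 4. Isotropic composites and saturation

**Proof of Theorem 1.** Choose the unit of length so that (F) holds. The inverse of (1) has the form (2), with
$$\varepsilon=\eta=\frac1B,\qquad c_0=\frac{\bar n}B,\qquad b=\frac1r,\qquad A=\frac{rI-\varepsilon r^2R^{-1}J}{R^2+\varepsilon^2r^2}.$$

*Verification of (N) and (R).* The three-dimensional spectral measure of $h$ is a mixture of the uniform measures on spheres of radius $\varrho$. Call the mixing measure $\mu$. It is nonzero, and by (F) it has no atom at $0$. Averaging the increment bound over $|y|\le1/k$ gives $\mu([k,\infty))\le C/k$.

On a sphere of radius $\varrho$, the vertical frequency $q$ is uniformly distributed on $[-\varrho,\varrho]$. So the spectral density of $z\mapsto h(0,z)$ is $\int_{\varrho>|q|}(2\varrho)^{-1}d\mu$. Letting $q\to0$ gives
$$Q(0)=\pi\int\varrho^{-1}d\mu>0,$$
which is (N).

For $|x|\le1$, the same fact and Plancherel's theorem bound the square of the left side of (R) by
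$$\pi\|\psi\|_{L^2}^2\int\frac{\min(4,\varrho^2|x|^2)}{\varrho}\,d\mu\le C\|\psi\|^2_{L^2}\,|x|^2\Big(1+\log\frac1{|x|}\Big).$$
The last step is a sum over dyadic ranges of $\varrho$. For $|x|\ge1$, (R) follows from (F) and the boundedness of $h$. Thus (R) holds for every $s<1$. Theorem 2 applies with $\lambda=B^{-4/3}$ and gives the claim for $\sigma_*$.

*Inversion.* The horizontal block of $\rho_*$ is $(c_0J+\lambda\Sigma')^{-1}$, where $\Sigma'$ is the Schur complement of $\Sigma_{33}$ in $\Sigma$. The matrix $\Sigma'$ also satisfies bounds of the form (3).

Let $v=(c_0J+\lambda\Sigma')w$ be a unit vector. Then $v\cdot w\asymp\lambda|w|^2$. This gives $\lambda|w|\le C$, and then $|c_0||w|\le C$. Conversely, $1\le C(|c_0|+\lambda)|w|$. Therefore
$$v\cdot\rho_*v\asymp\frac{\lambda}{c_0^2+\lambda^2},\tag{18}$$
which gives both transverse laws. If $\bar n\ne0$, the horizontal block equals
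$$-c_0^{-1}J+\lambda c_0^{-2}J^T\Sigma'J+O(\lambda^2|c_0|^{-3}).\tag{19}$$

Finally, $1/(\rho_*)_{33}$ is the Schur complement of the horizontal block in $\Sigma+c_0\lambda^{-1}J$. By (3), that block has a uniformly bounded inverse, and the complement is bounded above and below. ∎

Formula (4) follows from Theorem 3, (19) and this last observation.

**Proof of Proposition 4.** We use the unscaled variables and take $c_0=0$. Since $|Q|\le Q(0)$, we have $Q\equiv0$. The spectral density of $z\mapsto\nabla h(0,z)$ is nonnegative and integrable, and it is smooth by (F). Its value at $q=0$ is $-\Delta Q(0)/2\pi=0$, so it is $O(q^2)$. Hence $\nabla h=\partial_zH$ for a centered $H\in L^2(\Omega)^2$.

For $e=(g,e_3)\in\mathbb R^3+L^2_{\rm pot}$, integration by parts gives $\mathbb E[hg]=\mathbb E[He_3]$. Take $D=\operatorname{diag}(\varepsilon,\varepsilon,1)$, and let $e$ be the electric field with mean $D^{-1}v$. Since $\eta\le\varepsilon$,
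$$|v|^2+|\Sigma v|^2\le C\big(\varepsilon^2\|g\|^2+\|e_3\|^2\big)\le C\,v\cdot\Sigma v .$$
This gives (3). The dichotomy stated after Proposition 4 follows from (18). ∎

## 5. Proof of Theorem 3

Here $\kappa\le\nu\to0$. Fix $\bar e\in\mathbb R^3$ and take $v=\kappa\bar e$ in Section 2. By (7) and Theorem 2,
$$\mathbb E(g,\dot u)=\bar e,\qquad\Sigma\bar e=\big(\mathbb E[\nu Ag+\xi Jg],\ \mathbb E[b\dot u]\big),\qquad E\le C.$$
Normalize $u$ to have mean zero on $\square=(0,1)^3$. Put
$$W(x,t)=\int_0^t\xi(x,t')\,dt',\qquad Y=J^T\nabla W .$$
Then $\operatorname{div}Y=0$ and $\operatorname{div}(\xi J\nabla u)=\operatorname{div}(u\,\partial_tY)$.

The first bound in (8) applies to every horizontal derivative of $h$. By Sobolev embedding in $x$, for all $k$ and $q<\infty$,
$$\mathbb E\,\|\xi[\psi]\|_{C^k([0,1]^2)}^q\le C_{k,q}\|\psi\|_{L^2}^q.\tag{20}$$

### Step 1. A Poincaré inequality uniform in $\nu$

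We claim that
$$\|u\|_{L^2(\square)}\le\mathcal Z\,\mathcal E,\qquad\mathcal E=\sqrt\nu\,\|g\|_{L^2(\square)}+\|\dot u\|_{L^2(\square)},\tag{21}$$
where each moment of the random constant $\mathcal Z$ is bounded uniformly in $\kappa$ and $\nu$.

Let $M$ be a power of $2$ with $1/(2M)\ge N_0\kappa$. For $0\le m<M$ put
$$I_m=\Big[\frac mM,\frac{m+1/2}M\Big],\qquad X_m=J^T\nabla\xi_{I_m},\qquad G_M=\frac1M\sum_mX_m\otimes X_m .$$
The fields $X_m$ are independent. By (9) and $|\hat\gamma|\le1$, the eigenvalues of $\mathbb EG_M$ are at least $2c$, for some fixed $c>0$.

Call $M$ *good* if the eigenvalues of $G_M$ are at least $c$ throughout $[0,1]^2$. The Marcinkiewicz–Zygmund inequality and (20) bound the $L^q(\Omega)$ norms of $G_M-\mathbb EG_M$ and of its gradient by $C_qM^{-1/2}$. Sobolev embedding and Markov's inequality then give
$$\mathbb P(M\text{ is not good})\le C_qM^{-q}\quad\text{for every }q.\tag{22}$$

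Suppose $M$ is good. Given $F\in C_c^\infty((0,1)^2)^2$, set
$$w(x,t)=\frac1M\sum_m\phi_{I_m}(t)\,X_m(x)\cdot G_M(x)^{-1}F(x).$$
Then $\int_0^1w\,\partial_tY\,dt=F$. Test (5) with $w$, and write $u=u_0(x)+\int_0^t\dot u$. This gives
$$\int u_0\operatorname{div}F\,dx=-\int_\square\Big(b\dot u\,\partial_tw+\nu Ag\cdot\nabla w+\dot u\int_t^1\partial_tY\cdot\nabla w\,dt'\Big).$$

The right side is bounded by $M\mathcal Z_M\|F\|_{H^1}\mathcal E$. Here $\mathcal Z_M\ge1$ is a fixed polynomial in the averages over $m$ of
$$\|X_m\|_{C^1}^2\qquad\text{and}\qquad\int_0^1\big\|\xi[\phi_{I_m}\mathbf 1_{(t,1)}]\big\|^2_{C^1}\,dt .$$
By (20), the moments of $\mathcal Z_M$ are uniformly bounded.

Every mean-zero $f\in L^2((0,1)^2)$ is the divergence of some $F\in H^1_0$ with $\|F\|_{H^1}\le C\|f\|_{L^2}$. So (21) holds with $\mathcal Z=CM\mathcal Z_M$, where $M$ is the first good value. If no admissible $M$ is good, the ordinary Poincaré inequality gives (21) with $\mathcal Z=C\kappa^{-1/2}$. That event has probability $O(\kappa^q)$ for every $q$. The moment bounds for $\mathcal Z$ now follow from (22) and Cauchy–Schwarz.

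By stationarity, (21) holds on every unit cube after subtracting the mean there. Chaining overlapping cubes and using Hölder's inequality, we conclude that
$$u\text{ is bounded in }L^q(\Omega;L^2_{\rm loc}(\mathbb R^3))\text{ for every }q<2.\tag{23}$$

### Step 2. Passage to the limit

The central limit theorem for finitely dependent variables identifies the limiting finite-dimensional laws of $W$. Estimate (20) gives tightness. Thus $W$ converges in law, locally uniformly with two horizontal derivatives, to a Gaussian field. The $t$-derivative of the limit, again denoted by $\xi$, has covariance $Q(x-x')\delta(t-t')$.

The triple $(u,\dot u,b\dot u)$ is tight in $H^{-1}_{\rm loc}$, jointly with its local $L^2$ norms. Pass to a subsequence and use Skorokhod's representation. Then, almost surely, $W$ converges as above and the triple converges weakly in $L^2_{\rm loc}$. Call its limit $(u,\dot u,\mathsf p)$.

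Products with the noise are defined by
$$u\,\partial_tf=\partial_t(uf)-\dot uf,\qquad\xi\nabla u=\nabla(u\,\partial_tW)-u\,\partial_t\nabla W .$$
These expressions pass to the limit as distributions. Also $\|\nu Ag\|\le C\sqrt\nu\to0$.

We next show that $\mathsf p=\bar b\dot u$. Given $\delta>0$, write
$$1/b-1/\bar b=\partial_z\zeta+\zeta_0,\qquad\|\zeta_0\|\le\delta,$$
with $\zeta$ stationary, bounded, and with bounded first derivatives. To obtain this decomposition, mollify $1/b-1/\bar b$ and subtract a long vertical moving average. That average is small in $L^2$ because $b$ has finite range.

Test (5) with $\kappa\,\zeta(x,t/\kappa)\,\varphi(x,t)$, where $\varphi\in C_c^\infty$. Before the limit we have $|\partial_tY|\le C\kappa^{-1/2}$. So (23) gives
$$\mathbb E\Big|\int b\dot u\,(\partial_z\zeta)\,\varphi\Big|\le C_\delta\sqrt\kappa .$$
Hence $\limsup\mathbb E|\int(\dot u-b\dot u/\bar b)\varphi|\le C\delta$. Since $\delta$ is arbitrary, $\mathsf p=\bar b\dot u$.

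The limit therefore solves
$$\bar b\int\dot u\,\partial_t\varphi=\int Y\cdot\partial_t(u\nabla\varphi),\qquad\varphi\in C_c^\infty(\mathbb R^3).\tag{24}$$
By (20) and (23), the tested fields and fluxes are uniformly integrable. So $\mathbb E(\nabla u,\dot u)=\bar e$, and along the subsequence
$$\Sigma\bar e\to\big(\mathbb E[J\xi\nabla u],\ \bar b\,\bar e_3\big).\tag{25}$$

Replace $u$ by $\mathbb E[u\mid\xi]$. Equation (24) is linear in $u$, with coefficients determined by $\xi$, so it is preserved. The two expectations above are preserved as well. We obtain a *corrector*, by which we mean a solution of (24) such that:

* $u$ is a measurable function of $\xi$;
* $(\xi,\nabla u,\dot u)$ is jointly stationary;
* $u\in L^q(\Omega;L^2_{\rm loc})$ for all $q<2$, and $\dot u\in L^2(\Omega;L^2_{\rm loc})$.

### Step 3. A corrector with mean gradient zero is constant

*Local energy identity.* Let a subscript $\delta$ denote mollification in $x$ by an even, compactly supported kernel. Both $Y$ and $\nabla Y$ are continuous. Friedrichs' commutator lemma therefore gives
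$$\operatorname{div}\big[(Yf)_\delta-Yf_\delta\big]\to0\ \text{ in }L^2_{\rm loc},\qquad f\in L^2_{\rm loc}.$$

Let $\chi\in C_c^\infty$. By density we may take $\varphi=(\chi u_\delta)_\delta$ in (24). Apply the commutator lemma with $f=u$ and with $f=\dot u$. The right side of (24) becomes
$$\int Y\cdot\partial_t\big(u_\delta\nabla(\chi u_\delta)\big)+o(1).$$
Now $2u_\delta\nabla(\chi u_\delta)=u_\delta^2\nabla\chi+\nabla(\chi u_\delta^2)$, and $\operatorname{div}Y=0$. Letting $\delta\to0$ gives
$$\bar b\int\dot u\,\partial_t(\chi u)=\frac12\int Y\cdot\partial_t(u^2\nabla\chi).\tag{26}$$

*Removing the cutoff.* Take $\chi=\chi_0(\cdot/N)$, with $\chi_0\geq0$ equal to $1$ near the origin. Let $\vartheta_n=\vartheta(\cdot-n)$, $n\in\mathbb Z^3$, be a smooth partition of unity subordinate to the cubes $\square_n=n+(-1,1)^3$. Let $\bar u_n$ be the mean of $u$ on $\square_n$. Put $f_n=u^2-\bar u_n^2$ and $W_n=W-W(\cdot,n_3)$. Then
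$$\int Y\cdot\partial_t(u^2\nabla\chi)=\sum_n\int\Big[\nabla W_n\cdot\partial_t\big(f_n\vartheta_nJ\nabla\chi\big)+W_n\,\partial_t\big(f_n\nabla\vartheta_n\cdot J\nabla\chi\big)\Big].$$
For smooth $u$, both sides equal $-\int W\,\partial_t(\nabla u^2\cdot J\nabla\chi)$. The general case follows by approximating $u$ and $\dot u$ in $L^2_{\rm loc}$.

Define
$$\Xi_n=\Big(1+\sup_{\square_n}\big(|W_n|+|\nabla W_n|\big)\Big)\Big(\|u-\bar u_n\|_{L^2(\square_n)}+\|\dot u\|_{L^2(\square_n)}\Big).$$
This is a stationary sequence in $L^{7/4}(\Omega)$. From (26) and the last identity,
$$N^{-3}\int\chi\,\dot u^2\le CN^{-4}\sum_{|n|\le CN}\Xi_n\big(\Xi_n+|\bar u_n|\big).\tag{27}$$
Constants solve (24). So for each $N$ we may subtract from $u$ the average of the $\bar u_n$ occurring in (27).

The noise $\xi$ is mixing under vertical shifts, hence ergodic under $\mathbb Z^3$. The increments of $(\bar u_n)$ are stationary, centered and in $L^{7/4}$. Consider the piecewise linear interpolations of $n/N\mapsto\bar u_n/N$. By the ergodic theorem they converge weakly to $0$ in $W^{1,7/4}$, almost surely. By Rellich's theorem they converge strongly in $L^{7/3}$.

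We also have $\sum\Xi_n^{7/4}=O(N^3)$. Hölder's inequality therefore gives $N^{-4}\sum\Xi_n|\bar u_n|\to0$. Moreover,
$$N^{-4}\sum\Xi_n^2\le N^{-4}\Big(\sum\Xi_n^{7/4}\Big)^{8/7}=O(N^{-4/7}).$$

By (27) and the ergodic theorem, $\dot u=0$. Then $\nabla u$ is a function of $\xi$ that is invariant under vertical shifts. It is therefore deterministic, and equal to its mean $0$.

### Step 4. Conclusion

By Step 3, two correctors with the same mean gradient differ by a constant. So the limit in (25) does not depend on the subsequence. Hence $\Sigma$ converges to a matrix $\Sigma_0(Q,\bar b)$ determined by $Q$ and $\bar b$ alone.

The transposed medium has $-h$ in place of $h$, and hence the same $Q$ and $\bar b$. Therefore $\Sigma_0=\Sigma_0^T$. By (25), its third row is $(0,0,\bar b)$. Thus $\Sigma_0=\operatorname{diag}(\mathsf K(Q,\bar b),\bar b)$, and $\mathsf K(Q,\bar b)$ is positive definite by Theorem 2.

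Replacing $(\eta,h)$ by $(\eta/\alpha,\alpha h)$, with $\alpha\ge1$, leaves $\sigma$ unchanged. This gives
$$\mathsf K(\alpha^2Q,\bar b)=\alpha^{4/3}\mathsf K(Q,\bar b),$$
and the identity extends to all $\alpha>0$ by inversion. Multiplying $\sigma$ by $\alpha$ gives $\mathsf K(\alpha^2Q,\alpha\bar b)=\alpha\mathsf K(Q,\bar b)$. Together these yield $\mathsf K(Q,\bar b)=\bar b^{-1/3}\mathsf K(Q,1)$, and we set $\mathsf K(Q)=\mathsf K(Q,1)$.

If $Q$ is radial, rotating the medium about the vertical axis leaves $Q$ unchanged. The symmetric matrix $\mathsf K(Q)$ then commutes with all rotations, so it is scalar. ∎

## References

[AAMN] D. Albritton, S. Armstrong, J.-C. Mourrat, M. Novack, *Variational methods for the kinetic Fokker–Planck equation*, Anal. PDE 17 (2024).

[AM] M. Avellaneda, A. J. Majda, *An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows*, Comm. Math. Phys. 138 (1991).

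[BM] M. Briane, G. W. Milton, *Bounds on strong field magneto-transport in three-dimensional composites*, arXiv:1105.3858.

[Bo] F. Bouchut, *Hypoelliptic regularity in kinetic equations*, J. Math. Pures Appl. 81 (2002).

[BS] D. J. Bergman, D. G. Stroud, *High field magnetotransport in composite conductors: the effective medium approximation revisited*, arXiv:cond-mat/0006351.

[DD] Yu. A. Dreizin, A. M. Dykhne, *Anomalous conductivity of inhomogeneous media in a strong magnetic field*, Sov. Phys. JETP 36 (1973), 127.

[DL] R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

[Fe] B. Fehrman, *Large-scale regularity in stochastic homogenization with divergence-free drift*, arXiv:2006.16892.

[GS] V. Guttal, D. Stroud, *Model for a macroscopically disordered conductor with an exactly linear high-field magnetoresistance*, arXiv:cond-mat/0502162.

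[H] C. Herring, *Effect of random inhomogeneities on electrical and galvanomagnetic measurements*, J. Appl. Phys. 31 (1960), 1939.

[IK] M. B. Isichenko, Ya. L. Kalda, *Anomalous resistance of randomly inhomogeneous Hall media*, Sov. Phys. JETP 72 (1991), 126.

[JKO] V. V. Jikov, S. M. Kozlov, O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.

[KM] C. Kern, G. W. Milton, *Limits to the Hall effect and other nonreciprocal effects in three-dimensional metamaterials*, arXiv:2509.01593; *Further fundamental bounds on the Hall effect in three-dimensional metamaterials*, arXiv:2509.19513.

[Kv] O. E. Kvyatkovskii, *Effective conductivity of an inhomogeneous medium in a strong magnetic field*, Sov. Phys. JETP 58 (1983), 120.

[Oe] K. Oelschläger, *Homogenization of a diffusion process in a divergence-free random field*, Ann. Probab. 16 (1988).
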